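# The spatial mixing threshold for finitary coding of Markov random fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van den Berg and Steif showed that a phase transition prevents a Markov random field from being a finitary factor of an i.i.d. process. We show that this is not the only obstruction. In every dimension $d\ge2$ there is a nearest-neighbour spin system with hard constraints whose unique Gibbs measure is not a factor of an i.i.d. process at all. It has weak spatial mixing with rate $n^{-(d-1)+o(1)}$. The exponent is sharp: a Markov field with rate $o(n^{-(d-1)})$ is finitarily *isomorphic* to an i.i.d. process. The isomorphism theorem holds under a weaker coupling condition, and shows that the Ising model on $\mathbb Z^d$ is finitarily isomorphic to an i.i.d. process exactly when $\beta\le\beta_c$.

## 1. Introduction

Distances are in the sup norm, and $Q_n=[-n,n]^d\cap\mathbb Z^d$. A *Markov field* of range $R$ is a stationary finite-valued field $X$ such that, for finite $V$, the restrictions $X_V$ and $X_{V^c}$ are independent given $X_{\partial V}$. Here $\partial V=(V+Q_R)\setminus V$. Write $P^\tau_{V,U}$ for the law on $U\subset V$ given a feasible configuration $\tau$ outside $V$. *Weak spatial mixing* with rate $\rho$ means that
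$$\|P^\tau_{V,U}-P^{\tau'}_{V,U}\|_{TV}\le |U|\,\rho(\operatorname{dist}(U,V^c))\tag{1}$$
for all $U,V,\tau,\tau'$, where $\rho(n)\to0$. It implies uniqueness of the Gibbs measure.

A factor map is *finitary* if each output symbol is almost surely determined by a finite window of the input. We write $X\cong Y$ if there is an isomorphism that is finitary in both directions. A field is *finitarily Bernoulli* if it is $\cong$ an i.i.d. field.

### Previous results

Van den Berg and Steif [4] proved that phase coexistence obstructs finitary coding from an i.i.d. field, and that it is the only obstruction for the Ising model. Häggström and Steif [9] constructed finitary codings at high noise. Spinka [16] did so under exponential weak spatial mixing, and more generally when
$$\limsup_{n\to\infty}\sum_\eta\min_\tau P^\tau_{Q_n,Q_{\alpha n}}(\eta)>0\quad\text{for some }\alpha\in(0,1).\tag{2}$$
The question motivating [16] is whether a phase transition is the only obstruction. Its open problem 3 asks whether (1), with any rate, implies finitary coding.

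Hoffman [10] found a Markov field that is $K$ but not Bernoulli, but the $K$ property gives no control over arbitrary boundary conditions. Austin [2] recently related Bernoullicity of a unique equilibrium measure to differentiability of the pressure.

Less is known about finitary isomorphism. Keane and Smorodinsky [11] proved that mixing finite-state Markov chains are finitarily Bernoulli. In higher dimensions, del Junco [5] coded ergodic Markov fields onto i.i.d. fields of smaller entropy. Meyerovitch and Spinka [13] showed that a finitary factor of an i.i.d. field can be coded with arbitrarily small entropy loss. By Gabor's theorem [7], such a factor need not be finitarily Bernoulli. To my knowledge, finitary isomorphism was open even for the planar Ising model at high temperature.

### New results

For a subshift of finite type $\Omega$, the *uniform specification* assigns to $V$ and $\tau\in\Omega$ the uniform law on the points of $\Omega$ that agree with $\tau$ off $V$.

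**Theorem A.** *For every $d\ge2$ there is a nonempty nearest-neighbour subshift of finite type $\Omega$ on $\mathbb Z^d$ whose uniform specification satisfies (1), for all $\tau,\tau'\in\Omega$, with*
$$\rho(n)\le C\,n^{-(d-1)}\exp\big(C(\log n)^{7/8}\big).$$
*Its unique Gibbs measure is not a factor of an i.i.d. field, finitary or otherwise.*

This answers the question of [16] negatively. The example uses hard constraints, which [16] allows. I do not settle the question for strictly positive specifications.

For the positive result, let $Y$ be a random partial configuration with random domain $\operatorname{dom}Y\subset Q_n$. Call $Y$ *universal* if, for every boundary condition on $Q_n$, the conditional law of $X_{Q_n}$ can be coupled with $Y$ so that $X$ extends $Y$. Call $X$ *coalescent* if there is $\kappa>0$ such that, for every $m$, some box $Q_n$ has a universal $Y$ with
$$\mathbb E\,\#\{v:v+Q_m\subset\operatorname{dom}Y\}\ge\kappa|Q_n|.\tag{3}$$

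**Theorem B.** *Every coalescent Markov field is finitarily Bernoulli. This includes every Markov field satisfying (2), and every one satisfying (1) with $\liminf n^{d-1}\rho(n)=0$.*

Entropy is therefore a complete invariant for finitary isomorphism of coalescent Markov fields on $\mathbb Z^d$. Together, the theorems identify $d-1$ as the critical mixing exponent for three properties: being a factor of an i.i.d. field, being a finitary factor of one, and being finitarily Bernoulli.

**Corollary C.** *Let $d\ge2$. A stationary Gibbs measure of the zero-field ferromagnetic Ising model is finitarily Bernoulli if and only if $\beta\le\beta_c$. The ferromagnetic Potts model is finitarily Bernoulli for $\beta<\beta_c$, and also at $\beta_c$ when $d=2$ and $q\le4$.*

## 2. Proof of Theorem A

We build a hierarchy of random point sets. Each point passes information to its children by Shamir's secret sharing [14]. A few children learn nothing, which gives spatial mixing. Changing the information changes almost every child, which rules out being a factor of an i.i.d. field.

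We enforce the hierarchy by local rules, using self-simulation as in Gács [8] and Durand, Romashchenko and Shen [6]. A rigid grid would produce many Gibbs measures, so the simulation runs on the random point sets.

### 2.1. Random nets

Given $\delta>0$, an *$\ell$-net* is a set $G\subset\mathbb Z^d$ that meets every translate of $Q_\ell$ and whose points are more than $\delta\ell$ apart. A *net measure* in a finite set $V$, with activity $z$, gives probability proportional to $z^{|G\cap V|}$ to the nets agreeing with a fixed net off $V$.

**Lemma 1.** *There are powers of two $b$ and $\delta\le1/8$, depending only on $d$, with the following property. Let $\ell$ be a large power of two and $z=b(4/\ell)^d$. Then the marginals on $U$ of any two net measures in $V$ are within total variation distance*
$$C|U|\exp(-c\operatorname{dist}(U,V^c)/\ell).$$

*Proof.* We use an exchange argument in the style of van den Berg [3]. Let $G,G'$ be independent samples of the two measures. Partition $\mathbb Z^d$ into cubic *blocks* of side $\ell/2$. Every translate of $Q_\ell$ contains at least two blocks.

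A block is *bad* if it misses $G$, misses $G'$, or contains a point of the multiset $G\uplus G'$ lying within $\delta\ell$ of another point of that multiset. Let $K$ consist of $U$ and all bad blocks reachable from $U$ through bad blocks, with gaps at most $10\ell$. Let $A$ be the union of the blocks within $5\ell$ of $K$.

If $A\subset V$, exchange $G$ and $G'$ on $A$. Consider a translate of $Q_\ell$ meeting both $A$ and $A^c$. All its sites are at distance between $3\ell$ and $8\ell$ from $K$, so it meets no bad block. Hence the exchange produces two nets. It also preserves the bad blocks and the product of the weights. It is thus a measure-preserving involution of $\{A\subset V\}$ that exchanges the configurations on $U$. It remains to bound $\mathbb P(A\not\subset V)$.

Given everything outside a block contained in $V$, the block misses $G$ with probability at most $1/b$. Indeed, if it is empty, we may insert a point anywhere in its central cube of side $\ell/4$.

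Now take $s$ blocks, pairwise $20\ell$ apart and at least $10\ell$ from $V^c$. A bad block has at least one of three types:

1. some block within $3\ell$ of it misses $G$;
2. some block within $3\ell$ of it misses $G'$;
3. neither of these holds.

All $s$ blocks have type 1 with probability at most $(C/b)^s$, and likewise for type 2.

In type 3 there is a close pair $x\in G$, $x'\in G'$ at each block. Deleting all the points $x$ leaves a net, since every translate of $Q_\ell$ containing one of them contains two occupied blocks. The probability that $s$ specified points are present and can be deleted together is at most $z^s$. Summing over the pairs, all $s$ blocks have type 3 with probability at most
$$(C\ell^d(\delta\ell)^dz^2)^s\le(C'\delta^db^2)^s.$$

We may assume that $\operatorname{dist}(U,V^c)/\ell$ is large. If $A\not\subset V$, there is a chain of $N=\lceil c\operatorname{dist}(U,V^c)/\ell\rceil$ distinct bad blocks starting near $U$ and staying $10\ell$ from $V^c$. There are at most $|U|C^N$ possible chains. Each contains $cN$ blocks that are pairwise $20\ell$ apart, and a third of those have the same type. The constants here do not depend on $b$ or $\delta$. Choosing $b$ large and then $\delta$ small completes the union bound. ∎

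In particular, there is a unique infinite-volume net measure. It is stationary, and the same bound compares it with any finite-volume net measure.

### 2.2. Hierarchies

Let $j_0=k_0^2$, where $k_0$ will be large. For $j\ge j_0$ put
$$\ell_j=2^{j^2},\qquad t_j=(\ell_j/\ell_{j-1})^{d-1}.$$
Let $\mathbb F_j$ be the field with $2^{d(j^2+2)}$ elements. Using binary expansions and padding with zeros, regard $Q_{\ell_j}$ as a subset of $\mathbb F_j$, and $\mathbb F_{j+1}^2$ as a subset of $\mathbb F_j^4$.

A *layer* of level $j$ is an $\ell_j$-net $G_j$ with a polynomial $f_g$ over $\mathbb F_j$, of degree less than $t_j+4$, at each $g\in G_j$. The top four coefficients of $f_g$ form its *secret*. The other $t_j$ form its *pad*. We treat points of different levels as distinct objects.

The *parent* $p$ of $g\in G_j$ is the nearest point of $G_{j+1}$. Ties are always broken lexicographically. The *sharing rule* at $g$ is
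$$\text{secret of }f_g=\big(g-p,\ f_p(g-p)\big).\tag{4}$$
A *hierarchy* is a sequence of layers, one for each $j\ge j_0$, obeying (4).

**Lemma 2.** *If $j_0$ is large, no random hierarchy is a factor of an i.i.d. field.*

*Proof.* First compare two deterministic hierarchies. Call $g\in G_j$ *matched* if $g\in G_j'$ and $f_g=f'_g$.

An unmatched point $g$ has at most $t_j+3$ matched children. Indeed, by (4), a matched child $h$ has parent $g$ in both hierarchies, and $h-g$ is a root of $f_g-f'_g$.

The ancestors of a site $v$ in the first hierarchy are its nearest point of $G_{j_0}$, that point's parent, and so on. The level-$j$ ancestor is within $2\ell_j$ of $v$. For $j_0<j\le n$, the fraction of sites of $Q_{\ell_n}$ whose ancestor is matched at level $j-1$ and unmatched at level $j$ is therefore at most
$$C\ell_j^{-d}(t_j+3)\ell_{j-1}^d\le C'\ell_{j-1}/\ell_j.$$
These bounds sum to at most $1/2$ when $j_0$ is large.

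Suppose that $G_n\cap G_n'\cap Q_{3\ell_n}=\emptyset$. Then no site of $Q_{\ell_n}$ has a matched ancestor at level $n$, so at least half have an unmatched ancestor at level $j_0$. View the bottom layers as finite-valued fields $\xi,\xi'$. We obtain $\eta>0$, independent of $n$, such that
$$G_n\cap G_n'\cap Q_{3\ell_n}=\emptyset\ \Longrightarrow\ \xi,\xi'\text{ differ on at least }\eta|Q_{2\ell_n}|\text{ sites of }Q_{2\ell_n}.\tag{5}$$

Now suppose a hierarchy is a factor of an i.i.d. field $\omega$. Choose $a$ so that some function of $\omega_{Q_a}$ predicts $\xi_0$ with error probability at most $\eta/8$. The set $\Theta=G_n\cap Q_{3\ell_n}$ has boundedly many points, so $H(\Theta)=O(\log\ell_n)$.

Marton's inequality [12] says that a product measure $P$ on $N$ coordinates can be coupled with any measure $P'$ with expected Hamming distance at most $\sqrt{N D(P'\|P)/2}$. Apply it to the law of $\omega$ on $Q_{2\ell_n+a}$, conditioned on each value of $\Theta$. This gives a copy $\omega'$ of $\omega$, independent of $\Theta$, whose expected Hamming distance from $\omega$ on that box is at most
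$$\sqrt{|Q_{2\ell_n+a}|\,H(\Theta)/2}=o(\ell_n^d).$$
The bottom layers produced by $\omega$ and $\omega'$ thus differ on an expected fraction at most $\eta/4+o(1)$ of $Q_{2\ell_n}$. But independence and stationarity give $\mathbb P(\Theta\cap G_n'\ne\emptyset)=O(\ell_n^{-d})$. This contradicts (5). ∎

### 2.3. Enforcing a hierarchy by local rules

For $k\ge k_0$ put
$$L_k=\ell_{k^2}=2^{k^4},\qquad J_k=2^{4dk^2},\qquad T_k=2^{\lfloor k^{5/2}\rfloor}.$$
The points of $G_{k^2}$ are the *hosts* of *stage* $k$. The *cell* of a host is the set of sites for which it is the nearest host. A stage-$k$ configuration is a layer of level $k^2$ together with a *mark* of $J_k$ bits at each host.

Let $M$ be a deterministic one-tape Turing machine, specified below. On accepting, it returns to the first tape square and stays there. The *view* of a host $g$ is the string consisting of:

- the transition table of $M$ and the number $k$;
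- the triples $(g'-g,\ f_{g'},\ \text{mark of }g')$ for all hosts $g'$ within $3L_k$ of $g$, in lexicographic order and in fields of fixed width.

Let $\Omega_k$ be the set of stage-$k$ configurations in which $M$ accepts every view in fewer than $T_k$ steps. This is a subshift of finite type.

**Circuits.** Fix a layer of level $k^2$, where $k>k_0$. Each host owns $N_k=J_k+T_k^2$ variables: the bits of its mark, and the entries of a $T_k\times T_k$ space-time diagram of $M$. Impose these constraints:

- Each entry of the first row equals the corresponding entry of the initial tape. This is determined by the layer and at most one mark bit of a host within $3L_k$.
- Each later entry follows from the three adjacent entries of the preceding row.
- The first entry of the last row is accepting.

Satisfying assignments correspond bijectively to the markings that make the layer a point of $\Omega_k$. Join each entry to the other variables in its constraint. The resulting graph has bounded degree and no isolated vertex. It depends only on the positions of the hosts.

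**Wires.** Give the $i$-th variable of $g$ the *home* $g+4iL_{k-1}(1,\dots,1)$. This is within $L_k$ of $g$. Draw each edge as a *wire*: the lattice path from one home to the other that corrects coordinates $1,\dots,d$ in turn, starting at the constrained entry.

**(W1)** A wire stays within $4L_k$ of the owners of both its endpoints.

**(W2)** Each translate of $Q_{L_{k-1}}$ meets at most $C$ wires.

**(W3)** The sites within $100L_{k-1}$ of a wire have upper density at most $CN_k(L_{k-1}/L_k)^{d-1}<1$.

Property (W1) is immediate. For (W2), since $d\ge2$, every point of a wire shares its first or last coordinate with one of the two homes. Only boundedly many hosts are in range. For each, the spacing of the homes leaves at most two candidate variables, and each variable has bounded degree. For (W3), hosts have density at most $CL_k^{-d}$, and each has at most $CN_k$ wires of length at most $CL_k$.

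**Encoding.** An *input at stage $k$* consists of layers of levels $k^2,\dots,(k+1)^2$, obeying (4) below the top level, together with marks making the top layer a point of $\Omega_{k+1}$. It determines a satisfying assignment of the stage-$(k+1)$ circuit.

Define a stage-$k$ configuration $\Phi_k(\text{input})$ by writing the following in the mark of each host $u\in G_{k^2}$. Use a canonical format and coordinates relative to $u$.

**(M1)** For $k^2<j\le(k+1)^2$, the level-$j$ layer in the window $u+Q_{20\ell_j}$.

**(M2)** The names and values of both endpoints of every stage-$(k+1)$ wire meeting $u+Q_{L_k}$.

**(M3)** The *counter*
$$w(u)=\sum_{k^2<j\le(k+1)^2}e_j\,|G_j\cap\operatorname{cell}(u)|+w'(u).$$

The counter is written in unary, as $w(u)$ ones followed by zeros, in the second half of the mark. The term $w'(u)$ is the number of counter bits of stage $k+1$ that equal $1$ and have their home in $\operatorname{cell}(u)$. The positive integer $e_j$ is defined by
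$$2^{-e_j}|\mathbb F_j|^{t_j}=b(4/\ell_j)^d.\tag{6}$$
The counters will supply the activities required by Lemma 1.

By (W2), for large $k$ the first two items take at most $2^{3dk^2}$ bits, and $w(u)\le2^{3dk^2}$. So everything fits in the mark.

**The machine.** On the view of $u$, the machine accepts exactly when these tests succeed.

1. The mark of $u$ has the prescribed format. Each recorded layer has points more than $\delta\ell_j$ apart, and has a point within $\ell_j$ of every site of $u+Q_{L_k}$. The variables named in (M2) are exactly those prescribed by the recorded top layer.
2. The mark agrees with every other mark in the view, on the overlaps of their windows and on their common variables.
3. Rule (4) holds at $u$, and at each recorded point in $u+Q_{L_k}$ of level below $(k+1)^2$.
4. The constraints of each variable whose home lies in $u+Q_{L_k}$ are satisfied.
5. The counter is correct.

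The view contains everything needed. In particular, every wire at a variable passes through its home, so (M2) contains the values used in tests 4 and 5.

The definition is not circular. We write the algorithm for an arbitrary transition table supplied in the input, and use that table in test 4. We then supply the algorithm's own table.

The tests take time polynomial in $J_k$:

- Coordinates and variable names have $O(k^4)$ bits, and each recorded layer has boundedly many points.
- The covering test asks whether boundedly many boxes cover a box. It suffices to split each coordinate at their endpoints.
- The wires in (M2) are found by division, as in the proof of (W2), and by listing the neighbours of boundedly many variables.
- The polynomials are written out in the view. Arithmetic in $\mathbb F_j$ takes time polynomial in $j$, since irreducible binary polynomials can be constructed in deterministic polynomial time [15].
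- Test 4 checks boundedly many entries of a diagram. It does not run the next stage's computation.

Since $J_k^C<T_k$ for large $k$, we can fix $k_0$ so that $M$ always finishes in time for all $k\ge k_0$.

**Lemma 3.** *The map $\Phi_k$ is a bijection from the inputs at stage $k$ onto $\Omega_k$. Moreover, $\Omega_{k_0}\ne\emptyset$.*

*Proof.* Every encoded input passes the tests and can be read back from its marks.

Conversely, take a point of $\Omega_k$. Call two hosts adjacent if they are within $3L_k$. The nearest hosts of neighbouring sites are adjacent or equal.

The hosts in a box $v+Q_{20\ell_j}$, with $j>k^2$, form a connected graph. Indeed, the nearest hosts of the sites of $v+Q_{20\ell_j-L_k}$ lie in the box and are connected, and every host in the box is within $2L_k$ of one of them. By test 2, all level-$j$ records of the site $v$ agree. The records thus define global layers, which are nets and obey (4) by tests 1 and 3.

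Similarly, the union of the wires at a variable is connected, so the hosts storing that variable form a connected graph. The variable therefore has a single value. By test 4 these values satisfy the circuit. We have recovered an input, and by tests 1 and 5 its encoding is the given point.

For nonemptiness, fix $n$ and choose layers up to level $(n+1)^2$ obeying (4), working downwards. By (W3), translate them so that no stage-$(n+1)$ wire meets $Q_{100L_n}$. Give the stage-$(n+1)$ variables arbitrary values. Define the marks at stages $n,n-1,\dots,k_0$ by (M1)–(M3), filling each diagram with the actual run of $M$, whether or not it accepts.

Only test 4 can fail. At stage $n$, all hosts in $Q_{99L_n}$ pass. If all stage-$(k+1)$ hosts in $Q_s$ pass, then so do all stage-$k$ hosts in $Q_{s-2L_{k+1}}$. Hence all stage-$k_0$ hosts in $Q_{L_n}$ pass. Let $n\to\infty$ and use compactness. ∎

Iterating Lemma 3, each point of $\Omega_{k_0}$ determines a hierarchy and marks at every stage, by translation-equivariant local rules. By Lemma 2, **no measure on $\Omega_{k_0}$ is a factor of an i.i.d. field.**

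### 2.4. The specification

On $\Omega_{k_0}$, give each host $u$ the weight $2^{-e_{j_0}-w(u)}$, and every other site the weight $1$. Each weight depends on a single symbol. Let $P_V^\tau$ be the corresponding Gibbs law on the points agreeing with $\tau$ off $V$.

Fix $k>k_0$. The *upper data* of a point are its layers of levels above $k^2$ and its marks of stages above $k$. Its *free data* are its nets and pads of levels at most $k^2$.

**Lemma 4.** *For fixed upper data, points of $\Omega_{k_0}$ correspond bijectively to arbitrary choices of free data. The symbol at $v$ depends on the free data only within distance $CL_k$ of $v$. A finite change of the free data multiplies the weight by*
$$\prod_{j_0\le j\le k^2}2^{-e_j\Delta_j},$$
*where $\Delta_j$ is the change in the number of points of $G_j$.*

*Proof.* Compute the secrets downwards by (4), and then the marks by $\Phi_k,\dots,\Phi_{k_0}$. Lemma 3 gives the bijection. The ranges over which these operations read free data sum to $O(L_k)$.

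Every charge in (M3) belongs to exactly one cell. So the total change of the stage-$i$ counters equals $\sum_{i^2<j\le(i+1)^2}e_j\Delta_j$ plus the total change of the stage-$(i+1)$ counters. At stage $k$ the total change is zero, because the upper data are fixed. Summing over $i$ gives the formula. ∎

By (6), given the upper data, the free nets have the specifications of independent net measures from Lemma 1. Their pads are independent and uniform.

### 2.5. Spatial mixing

Constants may now depend on $k_0$. Let $D=\operatorname{dist}(U,V^c)$ be large, and choose $k$ with $L_{k+1}\le D<L_{k+2}$.

Under $P^\tau_V$, condition on the upper data and on the free data outside $U+Q_{D/2}$. By Lemma 4, every completion of the free data still agrees with $\tau$ off $V$. The nets are therefore independent finite-volume net measures, with uniform pads.

The configuration $X_U$ depends only on the free data in $U+Q_{CL_k}$. By Lemma 1, replacing the free nets by independent *stationary* nets changes its law by at most
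$$Ck^2|U|L_k^d\exp(-cD/L_k)\le C|U|D^{-d}.\tag{7}$$
It remains to compare two choices of upper data when the free data have this stationary law.

**Seen points.** Let $E_i(v)$ be the event that a stage-$(i+1)$ wire meets $v+Q_{100L_i}$. Say that $g\in G_j$, where $j\le k^2$, is *seen from $v$* if $|g-v|\le30\ell_j$ and $E_i(v)$ holds for all $i\ge k_0$ with $(i+1)^2<j$. This depends only on the free nets.

Given the nets, the stage-$i$ marks in $v+Q_{10L_i}$ are determined by:

- the polynomials of levels $j\in(i^2,(i+1)^2]$ within $30\ell_j$ of $v$;
- the stage-$(i+1)$ marks in $v+Q_{10L_{i+1}}$, which are needed only if $E_i(v)$ holds.

This follows from (M1)–(M3) and (W1). If no point of level $k^2$ is seen from $v$, then some $E_i(v)$ with $i\le k-2$ fails, and the recursion stops there. In that case $X_v$ is a function of the free nets and the polynomials seen from $v$. This function does not involve the upper data.

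The events $E_i(v)$ depend on different nets, so they are independent. By (W3),
$$\mathbb P(E_i(v))\le2^{Ci^{5/2}}(L_i/L_{i+1})^{d-1}.$$
Also $\ell_j/L_i\le2^{Ci^3}$ for $i^2<j\le(i+1)^2$. Hence the number $s_j$ of level-$j$ points seen from some site of $U$ satisfies
$$\mathbb E s_j\le|U|\,2^{Ck^{7/2}}\ell_j^{-(d-1)}.\tag{8}$$

**Exposed points.** Working upwards, call a level-$j$ point *exposed* if it is seen from $U$ or has more than $t_j$ exposed children. The number $n_j$ of exposed points satisfies $n_j\le s_j+n_{j-1}/t_j$. Since $t_j=(\ell_j/\ell_{j-1})^{d-1}$, (8) gives
$$\mathbb P(n_{k^2}>0)\le\mathbb E n_{k^2}\le k^2|U|\,2^{Ck^{7/2}}L_k^{-(d-1)}.\tag{9}$$

Fix free nets with $n_{k^2}=0$. We claim that the joint law of the exposed polynomials does not depend on the upper data. Generate them level by level, downwards. Each has a fresh uniform pad, so only its secret matters.

If its parent is exposed, the secret is determined by a polynomial already generated. An unexposed parent of level $j$ has at most $t_j$ exposed children. Its pad is a uniform polynomial of degree less than $t_j$. The values it passes to those children are therefore independent and uniform, even given all higher levels and all other polynomials of level $j$. This proves the claim.

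For such nets, the law of $X_U$ is thus the same for all upper data. By (7) and (9),
$$\|P^\tau_{V,U}-P^{\tau'}_{V,U}\|_{TV}\le C|U|\big(D^{-d}+2^{Ck^{7/2}}L_k^{-(d-1)}\big).$$
Since $\log_2D=k^4+O(k^3)$, this is the rate in Theorem A. A Gibbs measure exists by compactness. It is unique by this estimate, and hence stationary.

Finally, the symbol weights have the form $2^{-E(a)}$ with $E(a)$ an integer. Replace each symbol $a$ by $2^{\max E-E(a)}$ interchangeable copies, which makes the specification uniform. Then pass to a higher block presentation, which makes the constraints nearest-neighbour. These operations change only the constants in the mixing bound, and the original field is a factor of the new one. This proves Theorem A. ∎

## 3. Proof of Theorem B

We first show that a coalescent field becomes finitarily Bernoulli when an arbitrarily small i.i.d. field is adjoined. We then find such an i.i.d. field inside the Markov field itself.

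### 3.1. Criteria for coalescence

Under (2), let $Y$ equal the pattern $\eta$ on $Q_{\alpha n}$ with probability $\min_\tau P^\tau_{Q_n,Q_{\alpha n}}(\eta)$, and let it be empty otherwise. This $Y$ is universal, and (3) follows along a subsequence.

Now suppose that $\liminf n^{d-1}\rho(n)=0$. We deduce (2) by a short form of Alexander's ratio mixing argument [1].

Let $\eta,\sigma,\tau$ be feasible patterns on $Q_n,\partial Q_{2n},\partial Q_{4n}$. Apply (1) in $Q_{4n}\setminus Q_n$. The laws of $\sigma$ given $\tau$ and given $\eta$ are within $|\partial Q_{2n}|\rho(n+1)$ in total variation. This is at most $1/2$ for infinitely many $n$. For those $n$, the Markov property and Cauchy–Schwarz give
$$\frac{\mathbb P(\eta\mid\tau)}{\mathbb P(\eta)}=\sum_\sigma\frac{\mathbb P(\sigma\mid\tau)\mathbb P(\sigma\mid\eta)}{\mathbb P(\sigma)}\ge\Big(\sum_\sigma\sqrt{\mathbb P(\sigma\mid\tau)\mathbb P(\sigma\mid\eta)}\Big)^2\ge\frac14 .$$
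Thus (2) holds.

### 3.2. A relative isomorphism theorem

All fields in the rest of this section are stationary and countable-valued. Call $U$ *simple over $W$* if, given $W$, the variables $U_v$ are independent, and the conditional law of $U_v$ is almost surely determined by a finite window of $W$.

We use two results of Meyerovitch and Spinka for $\mathbb Z$-processes.

- I.i.d. processes of equal entropy are finitarily isomorphic [13, Theorem 3.1]. Applying this to each row gives the same statement on $\mathbb Z^d$.
- Let $W$ be ergodic and aperiodic. If $U,U'$ are simple over $W$ and $H(U_0\mid W)=H(U'_0\mid W)$, then $(W,U)\cong(W,U')$ by a map fixing $W$. This is a special case of [13, Theorem 3.2].

**Lemma 5.** *The second statement holds on $\mathbb Z^d$ whenever $W$ is a nonconstant factor of an i.i.d. field.*

*Proof.* Let $\widetilde W_v$ record $W_v$ and the conditional laws of $U_v$ and $U'_v$. This is a countable-valued finitary factor of $W$. Each row of $\widetilde W$ is mixing and nonconstant, hence ergodic and aperiodic.

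Apply the same one-dimensional isomorphism to every row of $(\widetilde W,U)$. Given $W$, the rows of $U$ are independent, and the law of each is determined by the corresponding row of $\widetilde W$. The output therefore has the conditional law of $U'$. The map commutes with all translations and is finitary in both directions. ∎

### 3.3. Adjoining a little randomness

**Proposition 6.** *Let $X$ be a coalescent Markov field, and let $B$ be an independent finite-valued i.i.d. field of positive entropy. Then $(X,B)$ is finitarily Bernoulli.*

*Proof.* **Step 1: nested regions.** We construct finite *regions* of levels $k=1,2,\dots$, any two of which are nested or more than $R$ apart.

Suppose the regions of lower levels have diameter at most $D$. Choose a large $m_k\ge10(D+R)$, and a universal $Y_k$ on a box $Q_{n_k}$ satisfying (3) with $m=2m_k$. Partition space into cubes of side $m_k$, and shrink $\operatorname{dom}Y_k$ to the union of the cubes it contains. Then (3) still holds with $m=m_k$, and there are at most $2^{|Q_{n_k}|/m_k^d}$ possible domains.

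Independently of everything else, make each site a *$k$-seed* with probability $p_k=1/|Q_{n_k}|$. A $k$-seed $u$ is a *centre* if no other $k$-seed is within $4n_k$. Its region $K$ is the box $u+Q_{n_k}$ together with all maximal lower-level regions within distance $R$ of that box. These are the *children* of $K$. Write $K^\circ$ for $K$ with its children removed. The nesting and separation property is preserved.

Let $A_v$ be the set of $k$ for which $v$ is a $k$-seed. If $m_k$ grows fast enough, $A$ is a countable-valued i.i.d. field of arbitrarily small entropy. The arrangement of regions inside a level-$k$ region is determined by a bounded window of $A$.

**Step 2: certificates.** Fix $A$ and a region $K$. Given $X_{\partial K}$, the law of $X$ on the box of $K$ is a mixture of the laws given boundary conditions on that box. So it can be coupled to extend a translate of $Y_k$. Restrict this coupling to $K^\circ$. Fix one such coupling for each arrangement and boundary condition, consistently under translation.

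Given $(X,A)$, sample a *certificate* $Y(K)$ from this coupling conditioned on $X_{K^\circ}$, independently for different regions. Then:

- $X$ extends $Y(K)$;
- the sampling uses $X$ only on $K^\circ\cup\partial K$;
- given $A$ and $X$ off $K$, the certificate has the law of the translate of $Y_k$ restricted to $K^\circ$.

Store each certificate at the centre of its region, and call the resulting field $Y$. It is simple over $(X,A)$. Given $X$, a certificate is determined by its domain, so
$$H(Y_0\mid X,A)\le\sum_k m_k^{-d}\log2.$$
We may therefore arrange that
$$H(A_0)+H(Y_0\mid X,A)<H(B_0).\tag{10}$$

**Step 3: records.** Call a child $K'$ of $K$ *sealed* if $\partial K'\subset\operatorname{dom}Y(K)$. Define the *record* $Z(K)$ recursively. It consists of $Y(K)$, the records of all children, and the full configuration $X_{K'}$ on every sealed child.

*Claim.* Given $A$, the record $Z(K)$ is independent of the pair consisting of $X$ off $K$ and the certificates of regions not contained in $K$. Its law depends only on the arrangement inside $K$.

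Those other certificates use only $X$ off $K$. So it suffices to show that the law of $Z(K)$ given $X$ off $K$ does not depend on the boundary condition.

This holds for $Y(K)$ by construction. Condition further on $Y(K)$ and $X_{K^\circ}$. By the Markov property, the contents of the children are now independent. For a sealed child, the law of $(X_{K'},Z(K'))$ depends only on $X_{\partial K'}$, which is part of $Y(K)$. For any other child, the law of $Z(K')$ does not depend on its boundary, by induction. This proves the claim.

Given $A$, it follows that records of disjoint regions are independent. All certificates are also mutually independent: in any finite family, apply the claim to a minimal region and remove it.

**Step 4: every spin is recorded.** Let $F_k$ be the event that the box of some level-$k$ region $K$ contains $Q_{m_k}$, and that
$$Q_{m_k}\cap K^\circ\subset\operatorname{dom}Y(K).$$
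On $F_k$, the origin lies in $\operatorname{dom}Y(K)$ or in a sealed child. In either case $Z(K)$ contains $X_0$.

Given $A$, the events $F_k$ are independent, and
$$\mathbb P(F_k\mid A)\ge\pi_k:=\sum_{u\text{ a level-}k\text{ centre}}\mathbb P(Q_{m_k}-u\subset\operatorname{dom}Y_k).$$
The variables $\pi_k$ are independent, since each uses only the $k$-seeds. A site is a centre with probability at least $cp_k$, so (3) gives $\mathbb E\pi_k\ge c\kappa$. Hence some $F_k$ occurs almost surely.

**Step 5: the isomorphism.** This step follows the idea of the pro-dependent processes of [13].

Let $U_k$ be the field of level-$k$ records, stored at their centres. Put $W_k=(A,U_1,\dots,U_k)$. Given $A$, the records of the maximal regions of level at most $k$ are independent, and each determines the records inside it. Hence $U_k$ is simple over $W_{k-1}$.

Let $I_k$ be blank except at $k$-seeds, where it takes independent values from a fixed finite distribution. Choose that distribution so that $I_k$ and $U_k$ have the same conditional entropy over $W_{k-1}$. Inductively, Lemma 5 gives
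$$W_k\cong(W_{k-1},I_k)\cong(A,I_1,\dots,I_k),$$
with each isomorphism extending the previous one. The induction also shows that $W_{k-1}$ is a factor of an i.i.d. field, as Lemma 5 requires.

The field $(A,I_1,I_2,\dots)$ is i.i.d. and countable-valued. It is a finitary function of $(X,A,Y)$, because $A_v$ specifies the finitely many $k$ for which $I_{k,v}$ must be computed.

Conversely, it determines each $W_k$ finitarily. By Step 4, a finite window of some $W_k$ determines $(X,A,Y)_0$. So $(X,A,Y)$ is finitarily Bernoulli.

In particular, $(X,A)$ is a factor of an i.i.d. field. Lemma 5 now gives $(X,A,Y)\cong(X,A,I)$, where $I$ is an independent i.i.d. field of entropy $H(Y_0\mid X,A)$. By (10), there is a further independent i.i.d. field $I'$ with $B\cong(A,I,I')$. Therefore
$$(X,B)\cong(X,A,I,I')\cong(X,A,Y,I'),$$
which is finitarily Bernoulli. ∎

### 3.4. Finding the randomness inside the field

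**Proposition 7.** *Let $X$ be a nonconstant coalescent Markov field. Then $X\cong(X^*,B)$, where $X^*$ is a coalescent Markov field and $B$ is an independent finite-valued i.i.d. field of positive entropy.*

*Proof.* We use a marker argument, as is standard in finitary coding. By Proposition 6, $X$ is a finitary factor of an i.i.d. field $\omega$. In particular it is mixing and has positive entropy.

Positive entropy gives, for some $m$, two distinct feasible patterns $a,a'$ on $Q_{m+R}$ that agree off $Q_m$. Otherwise every box would be determined by its boundary.

**Non-overlapping patterns.** There are $r,c>0$ with the following property. For every $s\ne0$, some event of probability at least $c$, depending only on $\omega$ within distance $r$ of $\{0,s\}$, forces $X_0\ne X_s$. For large $s$, use independent local events forcing two different symbols. For each of the finitely many other $s$, mixing gives $\mathbb P(X_0\ne X_s)>0$, and finitariness gives the event.

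Put $n'=\lfloor n/100\rfloor$. Using order $n^d$ translates of these events with disjoint supports, we see that two distinct translates of $Q_{n'}$ carry the same pattern with probability at most $e^{-c'n^d}$. By a union bound, for large $n$ the pattern $a$ has a feasible extension $w$ to $Q_n$ in which all translates of $Q_{n'}$ carry different patterns. Let $w'$ be obtained from $w$ by replacing $a$ with $a'$. It is feasible by the Markov property.

Any two distinct occurrences of patterns from $\{w,w'\}$ have centres more than $n+m$ apart. Otherwise their overlap would contain a translate of $Q_{n'}$ avoiding both central copies of $Q_m$, giving a repeated pattern in $w$.

Switching one occurrence between $w$ and $w'$ therefore does not create, destroy or alter any other occurrence. By the Markov property, switching $w$ to $w'$ multiplies probabilities by the constant $\lambda=\mathbb P(w')/\mathbb P(w)$.

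**The splitting.** Let $X^*$ be $X$ with every occurrence of $w'$ replaced by $w$. For finite $F$, let $X^F$ be obtained by doing this only at centres in $F$. The law of $X^F$ has density
$$\prod_{v\in F}\varphi(x|_{v+Q_n})$$
with respect to the law of $X$, where $\varphi(w)=1+\lambda$, $\varphi(w')=0$, and $\varphi=1$ otherwise.

Each factor has diameter at most $2n$, so $X^F$ has the Markov property of range $2n$. This property passes to weak limits. Hence $X^*$ is a Markov field.

Given $X^F$, the original types of the occurrences in $F$ are independent, with odds $\lambda$. Since $X^*$ is a function of each $X^F$, the field of types is simple over $X^*$. It has positive conditional entropy, and together with $X^*$ it is a local recoding of $X$. The field $X^*$ is a nonconstant factor of an i.i.d. field, so Lemma 5 gives $X\cong(X^*,B)$.

Finally, $X^*$ is the image of $X$ under a local map of radius $h=n+m$. Apply this map, wherever it is determined, to a universal partial configuration for $X$ on $Q_N$. The result is universal for $X^*$ on $Q_{N+h}$, since $X^*$ off that box is a function of $X$ off $Q_N$. The windows in (3) lose only $h$ in radius. So $X^*$ is coalescent. ∎

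Applying Proposition 6 to $X^*$ proves Theorem B; the constant case is trivial. ∎

### 3.5. Proof of Corollary C

The Ising Gibbs measure is unique exactly when $\beta\le\beta_c$; see the references in [16]. In that case, sample the spins in $Q_n$ one at a time, using the same uniform variables for all boundary conditions. By monotonicity, all samples agree wherever the plus and minus samples agree. Their common restriction is therefore universal.

By uniqueness, the probability of disagreement at $v$ tends to zero as $\operatorname{dist}(v,Q_n^c)\to\infty$. So (3) holds, and Theorem B applies. For $\beta>\beta_c$ there is no finitary coding, by [4].

For the Potts model, condition (2) is verified in the stated regimes in [16]. ∎
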